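\documentclass[11pt]{article}
\usepackage{indentfirst,amsfonts,amsthm,amsmath,amssymb,enumerate,algorithmic}
\usepackage[boxed]{algorithm}
\usepackage[margin=1.0in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\poly}{\operatorname{poly}}
\newcommand{\E}{\operatorname{E}}
\newcommand{\loc}{\operatorname{loc}}
\newcommand{\gain}{\operatorname{gain}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\size}{\operatorname{size}}
\newcommand{\avg}{\operatorname{avg}}
\newcommand{\fin}{\operatorname{in}}
\newcommand{\fout}{\operatorname{out}}
\newcommand{\tO}{\tilde{O}}
\newcommand{\net}{\mathcal{N}}

\begin{document}
\title{A Distributed Minimum Vertex Cut Approximation Scheme}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the problem of finding a minimum weight vertex cut of a network in the \textsf{CONGEST} model. For edge cuts, a $(1+\epsilon)$-approximation in $\tO(D+\sqrt n)$ rounds has been known since 2014, and the exact problem was later solved in the same time. For vertex cuts, the best published ratio in this time is $O(\log n)$, and the exact algorithms are this fast only when the connectivity is polylogarithmic. We give a randomized algorithm that finds a $(1+\epsilon)$-approximate minimum weight vertex cut in $\poly(\log n/\epsilon)\cdot(D+\sqrt n)$ rounds, whatever the connectivity is. For constant $\epsilon$ this is optimal up to polylogarithmic factors. On a PRAM, the same algorithm has near-linear work and polylogarithmic depth.
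\end{abstract}

\section{Introduction}

A vertex cut of a connected graph $G=(V,E)$ is a set of vertices whose removal disconnects it. Given positive weights on the vertices, the minimum vertex cut problem asks for a vertex cut of the least total weight, which we denote by $\lambda$. With unit weights, $\lambda$ is the vertex connectivity. In the centralized setting, reductions to maximum flow solve the unweighted problem \cite{LNPSY21} and give $(1+\epsilon)$-approximations for the weighted one \cite{CQ21,Quanrud25,Mosenzon25} in almost linear time.

In the \textsf{CONGEST} model, $G$ is also the communication network, and every edge carries $O(\log n)$ bits per round. Let $D$ be its unweighted diameter. The complexity of minimum \emph{edge} cuts in this model is settled. Das Sarma et al.~\cite{DasSarma12} proved that any approximation needs $\tilde\Omega(D+\sqrt n)$ rounds. Ghaffari and Kuhn \cite{GK13} reached the ratio $2+\epsilon$ in $\tO(D+\sqrt n)$ rounds, and Su \cite{Su14} improved it to $1+\epsilon$ (see also \cite{NS14}). Dory, Efron, Mukhopadhyay and Nanongkai \cite{DEMN21} then found an exact algorithm with this running time.

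Much less is known for vertex cuts, and the published work concerns unit weights. Cuts of size one and two are treated in \cite{Thurimella97,PP22}. Jiang and Mukhopadhyay \cite{JM23} find a minimum vertex cut in $\tO(\lambda^3(D+\sqrt n))$ rounds. Blikstad, Jiang, Mukhopadhyay and Yingchareonthawornchai \cite{BJMY25} do so for every $\lambda$ in a sublinear number of rounds when $D$ is moderately small, but their bound exceeds $\sqrt n$ by a polynomial factor. To our knowledge, the best published result for every $\lambda$ in $\tO(D+\sqrt n)$ rounds is still the $O(\log n)$-approximation of Censor-Hillel, Ghaffari and Kuhn \cite{CGK14}. We give an approximation scheme, and it allows weights.

\begin{theorem}\label{thm:main}
Let $G$ be a connected graph that is not complete, with vertex weights in $\{1,\ldots,n^{O(1)}\}$, and let $\epsilon\in(0,1)$. A vertex cut of weight at most $(1+\epsilon)\lambda$ can be found w.h.p.\ in $\poly(\log n/\epsilon)\cdot(D+\sqrt n)$ rounds of \textsf{CONGEST}. It can also be found w.h.p.\ on a PRAM with $|E|\cdot\poly(\log n/\epsilon)$ work and $\poly(\log n/\epsilon)$ depth.
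\end{theorem}

The lower bound of \cite{DasSarma12} applies here too. Its networks have $O(n)$ edges, so we may subdivide each edge by a vertex of the same weight and give the old vertices huge weights. For the parallel statement, the closest results are those of Jiang and Yun \cite{JY25}, for small unweighted cuts, and of Haeupler, Jiang, Long, Saranurak and Wang \cite{HJLSW25}, who approximate vertex-capacitated flows with $|E|^{1+o(1)}$ work and $n^{o(1)}$ depth.

The scheme of \cite{Su14} samples edges until the minimum cut is small, and then packs trees until one of them crosses it once. Neither step carries over. Keeping vertices with probability $p$ can reduce the connectivity to about $p^2\lambda$ \cite{CGGHK15}, and a small vertex cut can break every spanning tree into many pieces. The usual route to fast approximate flows \cite{Sherman13} is blocked as well, since vertex capacities admit no good oblivious routing \cite{HKLR07}.

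We keep one feature of tree packing: it is enough to treat one fixed, unknown cut well. We first build a connected auxiliary graph, the \emph{guide}, which this cut crosses only polylogarithmically often. We then compute flows that respect the vertex weights but not flow conservation, and repair the errors by a transshipment in the guide. A reweighting argument makes the repairs avoid the unknown cut, although they may be enormous elsewhere. So we can \emph{add} the repair capacity to the graph, at almost no cost to that cut. After logarithmically many additions we hold an essentially exact minimum cut between two terminal sets in the enlarged graph. This is what the isolating cuts technique requires.

Several ingredients are borrowed. Isolating cuts are due to \cite{LP20,AKT21}, and their use with sampled terminals for vertex cuts to \cite{LNPSY21,CQ21}. Making approximate cuts uncrossable by refining the two sides in turn is the idea behind fair cuts \cite{LNPS23}. Repairing conservation errors by a separate routing follows Sherman \cite{Sherman13}, and our doubling arguments follow Clarkson \cite{Clarkson95} and Assadi \cite{Assadi24}. The guide is built by merging components along matchings, as in \cite{CGK14}, with the help of fault-tolerant sampling \cite{DK11} and maximum adjacency orderings \cite{NI92,KW96}. Our only black boxes are connected components \cite{KP95,Thurimella97} and approximate shortest paths and transshipment \cite{RGHZL22}.

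\section{Distributed Minimum Vertex Cut Approximation}

From now on $\tO(\cdot)$ hides factors $\poly(\log n/\epsilon)$. We prove the ratio $1+O(\epsilon)$ for $1/n\le\epsilon\le1/10$. For smaller $\epsilon$, the graph can be collected at one vertex, or, on a PRAM, we use $\epsilon=n^{-O(1)}$ in the same way, as $1/\epsilon$ is then polynomially bounded without loss of generality. We multiply all weights by a large power of $n$, so that additive terms of size $\tO(n)$ are negligible compared with $\lambda/\tO(1)$. Let $J=O(\log n)$ be the length of an ID and let $\gamma=\epsilon/(J+1)$.

For $Y\subseteq V$, let $N(Y)$ be the set of vertices outside $Y$ with a neighbor in $Y$, and let $N[Y]=Y\cup N(Y)$. A nonempty set $Y$ with $N[Y]\ne V$ is a \emph{shore}, and its cut is $N(Y)$. A \emph{separation} is a partition $(X,Q,Z)$ of the vertices with no edge between $X$ and $Z$. Its weight is $w(Q)$.

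An \emph{instance} consists of a connected graph, a number $\kappa$, two disjoint nonempty sets of \emph{terminals} $A$ and $B$, and a \emph{root} $r\in A\cup B$. Within an instance, terminals and vertices of weight above $2\kappa$ are given weight $2\kappa$. Vertices of weight $2\kappa$ are \emph{heavy}. A set of weight less than $2\kappa$ contains no heavy vertex, so it has its original weight. A separation is \emph{feasible} if $A\cap Z=B\cap X=\emptyset$. Consider a nonempty set $Y$ with $r\notin N[Y]$. It is a \emph{small shore} if $w(N(Y))\le(1+4\epsilon)\kappa$, and a \emph{target} if $w(N(Y))\le\kappa$. Targets appear only in the analysis.

\begin{lemma}\label{lem:separate}
Let $L$ be a fixed target containing exactly one terminal $s$. With probability at least $1-\gamma$, the subroutine \textup{Separate}$(G,A,B,\kappa)$ returns either a small shore, or a feasible separation $(X,Q,Z)$ with the following properties.
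\begin{enumerate}[(a)]
\item Let $L'=L\cap X$ if $s\in A$, and $L'=L\cap Z$ if $s\in B$. Then $s\in L'$ and $w(N(L'))\le(1+\gamma)\kappa$.
\item If $A=\{s\}$, then $w(Q)\le(1+\gamma)\kappa$.
\end{enumerate}
\end{lemma}

Algorithm \ref{alg:main} reduces the problem to this subroutine. It writes $\kappa_i=(1+\gamma)^i\kappa$. For a connected set $V_s$ with $r\notin V_s$, the graph $G_s$ consists of the edges with an endpoint in $V_s$, together with a new root $r_s$ joined to every vertex of $N(V_s)$. If $r$ appears in $G_s$, it is made heavy there.

\begin{algorithm}[H]
\caption{$(1+O(\epsilon))$-approximate minimum vertex cut}\label{alg:main}
\begin{algorithmic}[1]
\STATE Record $\{v\}$ for every vertex $v$.
\FOR{each power $\kappa$ of $1+\epsilon$ in $[1,2w(V)]$ and each power $\pi$ of $2$ in $[1/(4w(V)),1]$, repeating $\Theta(\epsilon^{-2}\log n)$ times}
\STATE Choose the root $r$ with probability proportional to its weight. Make $r$ a terminal, and make each other $v$ a terminal with probability $\min(1,\pi w_v)$.
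\FOR{$i\leftarrow1,\ldots,J$}
\STATE Split the terminals into $A_i$ and $B_i$ by bit $i$ of their IDs. Skip $i$ if one part is empty.
\STATE $(X_i,Q_i,Z_i)\leftarrow$ Separate$(G,A_i,B_i,\kappa_{i-1})$. If a shore is returned, record it and end the trial.
\ENDFOR
\STATE For each terminal $s\ne r$, take the vertices that lie in $X_i$ whenever $s\in A_i$ and in $Z_i$ whenever $s\in B_i$. If $s$ is one of them, let $V_s$ be its component in the graph they induce.
\STATE For all such $s$ in parallel, call Separate$(G_s,\{s\},\{r_s\},\kappa_J)$. Record the shore it returns, or the set $X\cap V_s$.
\ENDFOR
\STATE Among the recorded sets that are shores of $G$, output the one with the lightest cut.
\end{algorithmic}
\end{algorithm}

Two terminals differ in some bit, so the sets $V_s$ are disjoint and pairwise non-adjacent, and they avoid $r$. We check the approximation ratio. Let $L$ be an optimal shore, $S=N(L)$ and $R=V\setminus N[L]$. By symmetry assume $w(L)\le w(R)$. If $w(L)\le\epsilon\lambda$, then any single vertex of $L$ is a shore with cut weight at most $(1+\epsilon)\lambda$.

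Otherwise consider a trial with $\lambda\le\kappa\le(1+\epsilon)\lambda$ and $1/4\le\pi\, w(L\cup S)\le1/2$. We have $r\in R$ with probability at least $\epsilon/2$. Given this, with probability at least $\pi w(L)/2\ge\epsilon/16$, the set $L$ has exactly one terminal $s$ and $S$ has none. Then all $J+1$ relevant calls succeed with probability at least $1-\epsilon$, as follows. Suppose no small shore is returned. Repeated use of Lemma \ref{lem:separate}(a) gives sets $L\supseteq L_1\supseteq\cdots\supseteq L_J\ni s$ with $w(N(L_i))\le\kappa_i$, each a target for the next call. The component of $s$ in $G[L_J]$ lies in $V_s$, so it is a target in $G_s$. By Lemma \ref{lem:separate}(b) the last call has $w(Q)\le\kappa_{J+1}$. Thus $s\in X$ and $r_s\in Z$, and $X$ is a small shore of $G_s$.

A small shore of $G_s$ lies in $V_s$, has the same neighborhood in $G$, and is not adjacent to $r$. So in every case we record a shore of $G$ with cut weight at most $(1+4\epsilon)\kappa_J=(1+O(\epsilon))\lambda$. The repetitions make this happen w.h.p.

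\subsection{Separating the Terminals}\label{sec:separate}

Fix an instance and a target $L$. Put $S=N(L)$ and $R=V\setminus N[L]$, and call $L$ and $R$ the two \emph{sides}. The following lemma plays the role of the tree packing. We prove it in Section \ref{sec:guide}.

\begin{lemma}\label{lem:guide}
There is a number $\beta=\tO(1)$ and an algorithm that, with probability at least $1-\gamma/2$, returns either a small shore, or a connected graph $H$ with $O(n\log n)$ edges and a map $\loc:V\to V(H)$ for which there is a coloring $\chi:V(H)\to\{L,R\}$ with the following properties.
\begin{enumerate}[(a)]
\item At most $\beta$ edges of $H$ are bichromatic.
\item Call $v\notin S$ \emph{misplaced} if $\chi(\loc(v))$ is not the side of $v$. The misplaced vertices have total weight at most $\beta\kappa$, and none of them is heavy or in $N[r]$.
\end{enumerate}
\end{lemma}

We call $H$ the \emph{guide}, and speak of its \emph{nodes}. A vertex of $G$ is \emph{linked} if it is not heavy and not in $N[r]$. Its \emph{link} is a new edge from $v$ to $\loc(v)$.

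Separate maintains a supergraph $\hat G$ of $G$, terminal sets $\hat A\supseteq A$ and $\hat B\supseteq B$, and a feasible separation $(X,Q,Z)$ of $\hat G$. Every vertex of $\hat G$ has a location in $H$. We describe the operations on the side of $Z$. Those on the side of $X$ are symmetric. Let $U=Q\cup Z$, and call the vertices of $\hat B$ \emph{sinks}. A \emph{move} is a set $Y\subseteq U$ without sinks. Taking neighborhoods in $\hat G[U]$, it replaces $X$ by $X\cup Y$ and $Q$ by $(Q\cup N(Y))\setminus Y$. This lowers the weight of the separation by
\[
\gain(Y)=w(Y\cap Q)-w(N(Y)\setminus Q).
\]
Let $\omega=2\kappa n$. Adding a \emph{layer} means adding the following to $\hat G$, with all new vertices put in $Z$.
\begin{itemize}
\item For each node $z$ of $H$, a \emph{copy} $z'$ of weight $\omega$, located at $z$. If a sink is located at $z$, then $z'$ becomes a sink.
\item For each edge $e=z_1z_2$ of $H$, a \emph{connector} of some weight $c_e$, adjacent to $z_1'$ and $z_2'$ and located at $z_1$. For the link $e$ of each linked $v\in U$, a connector of some weight $c_e$, adjacent to $v$ and $\loc(v)'$ and located at $\loc(v)$.
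\item For each $v\in U$ that is not linked, including all vertices of earlier layers, a \emph{tie} edge from $v$ to $\loc(v)'$.
\item For some edges $uv$ of $\hat G[U]$, a \emph{glue} edge from $\loc(u)'$ to $\loc(v)'$. Loops and duplicates are dropped.
\end{itemize}

We lift $(L,S,R)$ to a partition $(\hat L,\hat S,\hat R)$ of $\hat G$. The connectors of bichromatic edges, and of links of misplaced vertices, go to $\hat S$. Every other added vertex goes to the side given by the color of its location. Then every vertex that is neither in $\hat S$ nor misplaced lies on the side of its location. A glue edge is \emph{safe} if neither $u$ nor $v$ is in $\hat S$ or misplaced. If all glue edges are safe, no edge joins $\hat L$ to $\hat R$, so the lift is a separation. Terminals are heavy, so each added terminal lies on the same side as the original terminal at its location.

\begin{lemma}\label{lem:improve}
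Let $\delta=1/\tO(1)$ and $\gamma\kappa/2\le\Delta\le\omega$. Suppose that $w(Q)\le\omega$, that no move has gain above $\Delta$, and that the lift is a separation of weight at most $2\kappa$. With probability at least $1-\delta$, the subroutine \textup{Improve}$(\Delta)$ adds a layer and then makes a move such that:
\begin{enumerate}[(a)]
\item its gain is nonnegative, and is within $\Delta/4$ of the largest gain of a move in the enlarged graph;
\item the new glue edges are safe, and $w(\hat S)$ grows by at most $\delta\kappa$.
\end{enumerate}
\end{lemma}

\begin{algorithm}[H]
\caption{Separate$(G,A,B,\kappa)$}\label{alg:separate}
\begin{algorithmic}[1]
\STATE Run the algorithm of Lemma \ref{lem:guide}. If it finds a small shore, return it.
\STATE $\hat G\leftarrow G$; \ $(X,Q,Z)\leftarrow(\emptyset,A,V\setminus A)$; \ $\Delta\leftarrow\omega$
\WHILE{$\Delta>\gamma\kappa/2$}
\STATE Call Improve$(\Delta)$ on the side of $Z$, and then on the side of $X$.
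\STATE $\Delta\leftarrow\Delta/2$
\ENDWHILE
\STATE Return the restriction of $(X,Q,Z)$ to $V$.
\end{algorithmic}
\end{algorithm}

\begin{proof}[Proof of Lemma \ref{lem:separate}]
There are $O(\log n)$ calls to Improve. Let $\delta$ be $\gamma/2$ divided by their number. With probability at least $1-\gamma$, the guide and all the calls succeed. The lift then remains a separation, with $w(\hat S)\le(1+\gamma/2)\kappa$.

The \emph{join} of separations $(X,Q,Z)$ and $(X^*,Q^*,Z^*)$ is the separation with outer parts $X\cup X^*$ and $Z\cap Z^*$. Their \emph{meet} has outer parts $X\cap X^*$ and $Z\cup Z^*$. Counting vertex by vertex gives
\begin{equation}\label{eq:modular}
w(\text{join})+w(\text{meet})=w(Q)+w(Q^*).
\end{equation}
The join and meet of feasible separations are feasible. Also, a feasible separation with $X^*\supseteq X$ and $Z^*\subseteq Z$ is at least as heavy as the result of the move $X^*\setminus X$.

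Let the \emph{gap} be $w(Q)$ minus the least weight of a feasible separation of $\hat G$. Neither adding a layer nor making a move of nonnegative gain can increase it, and no move gains more than the gap. We claim that the gap is at most $\Delta$ at the start of each iteration. This holds initially. Let $w_1$ and $w_2$ be the weights after the first and second calls of an iteration. Consider the separation of weight $w_1$ just after the second layer is added. Take its join and meet with any feasible separation, of weight $w^*$.

The join has the whole second layer in its first part. Deleting that layer, Lemma \ref{lem:improve}(a) for the first call shows that the join has weight at least $w_1-\Delta/4$. The same lemma for the second call shows that the meet has weight at least $w_2-\Delta/4$. By \eqref{eq:modular}, $w^*\ge w_2-\Delta/2$, which proves the claim. So the final gap is at most $\gamma\kappa/2$.

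Suppose $s\in A$. The other case is symmetric. As $\hat L$ contains no vertex of $\hat B$, the join of the final separation with $(\hat L,\hat S,\hat R)$ is feasible. So it has weight at least $w(Q)-\gamma\kappa/2$. By \eqref{eq:modular}, the meet has weight at most $(1+\gamma)\kappa$. The vertex $s$ is heavy and is not in $Z\cup\hat R$, so $s\in X\cap L$. The middle part of the meet contains the neighborhood of $X\cap L$ in $G$. This proves (a). If $A=\{s\}$, the lift itself is feasible, and (b) follows from the bound on the gap.
\end{proof}

\subsection{Improving a Separation}\label{sec:improve}

We begin with a multiplicative weights lemma that is used twice. Consider $\poly(n)$ arcs between vertices with weights in $[1,\poly(n)]$. A vector $f\ge0$ on the arcs is \emph{admissible} if at each vertex $v$, the total inflow $\fin(v)$ and the total outflow $\fout(v)$ are each at most $w_v$. Conservation is not required. Each arc $a$ has a \emph{width} $d_a>0$, and we write $\Psi(f)=\sum_ad_af_a$.

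\begin{lemma}\label{lem:scaling}
Let $0<\alpha\le1$. In steps $j=1,\ldots,T$ we can choose admissible vectors $f^j$, each before seeing a vector $h^j$ with $|h^j_a|\le d_a$, and afterwards compute $p^+_v,p^-_v\ge0$ such that $\sum_af^1_a\le1$ and
\begin{align}
\avg_jh^j_a&\le p^+_u+p^-_v+d_a\cdot O(\log n)/(\alpha T)\qquad\text{for every arc }a=(u,v),\label{eq:feas}\\
\sum_vw_v(p^+_v+p^-_v)&\le\avg_j\big(\langle f^j,h^j\rangle+\alpha\Psi(f^j)\big)+\Psi(f^1)/(\alpha T).\label{eq:value}
\end{align}
\end{lemma}
\begin{proof}
Start with $f_a=1/\poly(n)$. In step $j$, multiply each $f_a$ by $\exp(\alpha h^j_a/d_a)$. Next, each vertex $v$ finds the least $x\ge0$ such that multiplying its outgoing arcs by $\exp(-x/d_a)$ makes $\fout(v)\le w_v$, and applies these factors. Then the same is done for incoming arcs. Let $p^+_v$ and $p^-_v$ be the sums of the values $x$ that $v$ used for outgoing and incoming arcs, divided by $\alpha T$.

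Over all steps, $f_a$ is multiplied by $\exp\big(\alpha T(\avg_jh_a^j-p^+_u-p^-_v)/d_a\big)$. This factor is at most $\poly(n)$, which gives \eqref{eq:feas}. Since $e^y\le1+y+y^2$ for $|y|\le1$, the first multiplication of a step raises $\Psi$ by at most $\alpha\langle f^j,h^j\rangle+\alpha^2\Psi(f^j)$. While $v$ raises its parameter from $0$ to $x$, the rate at which $\Psi$ falls is the current outflow or inflow of $v$, which is at least $w_v$. So $\Psi$ falls by at least $w_vx$. Summing over the steps and using $\Psi\ge0$ gives \eqref{eq:value}.
\end{proof}

Improve keeps a length $0<\ell_e<4$ on each edge of $H$ and on each link of a vertex in $U$. Let $\size(e)$ be $\kappa$ for an edge of $H$ and $w_v$ for the link of $v$. Let $P=\sum_e\size(e)\,\ell_e$.

Given the lengths and a set of glue edges, we define a network $\net$. It consists of those edges of $H$ and links that have $\ell_e<2$, and a \emph{ground} node $t$ joined to every other node by an edge of length $1$. The two ends of each glue edge are identified, and the locations of sinks are identified with $t$. A vertex of $U$ that is not linked is represented in $\net$ by its location. A \emph{potential} is a $1$-Lipschitz function $\varphi$ on $\net$ with $\varphi_t=0$. Thus $|\varphi|\le1$, and $\varphi$ changes by at most $\ell_e$ across $e$ even if $e$ was left out.

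We use two primitives on $\net$, which are implemented in Section \ref{sec:impl}. The first is approximate transshipment. The second is a \emph{distance test} with a parameter $x$, applied to all edges $uv$ of $\hat G[U]$ at once. W.h.p., every edge whose two locations are within distance $x$ passes it. The locations of an edge that passes are within distance $O(x\log n)$.

The next lemma shows that a few random glue edges bring nearly all adjacent vertices close together in $\net$.

\begin{lemma}\label{lem:width}
Let $\delta'=1/\tO(1)$. We can choose glue edges and numbers $d_v>0$ such that $|\varphi_u-\varphi_v|\le d_u+d_v$ for every potential $\varphi$ and every edge $uv$ of $\hat G[U]$. With probability at least $1-\delta'$, the glue edges are safe and $\sum_{v\in U}w_vd_v\le\tO(P+\kappa)$.
\end{lemma}
\begin{proof}
Let $\rho=\delta'/(C\beta\log^2n)$ for a large constant $C$, and let $h=2\lceil\log_2|V(H)|\rceil+2$. We process the scales $\zeta=1,\frac12,\ldots,\zeta_{\min}$, where $\zeta_{\min}=1/\poly(n)$ is small enough.

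At each scale, start with $y_e=1/\poly(n)$ on every edge of $\hat G[U]$. A vertex $v$ is \emph{saturated} if the values on its edges sum to at least $w_v/2$. An edge is \emph{live} if it has no saturated endpoint and has not passed a test at this scale. In one step, we glue each live edge with probability $1-\exp(-\rho y_e/\kappa)$, run the distance test with $x=(h+1)\zeta$, and double $y_e$ on the edges that are still live. The sum at $v$ never exceeds $w_v$, and after $O(\log n)$ steps no edge is live. The vertices that are in $\hat S$ or misplaced weigh at most $(\beta+2)\kappa$. So a step creates at most $\rho(\beta+2)$ unsafe glue edges in expectation, and all glue edges are safe with probability at least $1-\delta'/2$.

We now bound the growth of $y$. A spanning tree of $H$ has length at most $P/\kappa$. Cutting its Euler tour partitions $V(H)$ into $n_\zeta\le2P/(\kappa\zeta)+1$ \emph{pieces}, each of diameter at most $\zeta$ in $\net$. View the sampling in one step as a Poisson process on the time interval $[0,1]$, in which $e$ arrives at rate $\rho y_e/\kappa$. Build a graph on the pieces by inserting an arriving edge when its two pieces are more than $h$ hops apart. This graph has no cycle of length at most $h$, so it has at most $2n_\zeta$ edges. An edge whose pieces are still more than $h$ hops apart at time $1$ was eligible for insertion at all times. Hence these edges have expected total value at most $2n_\zeta\kappa/\rho$. All other edges pass the test w.h.p. So at the end of the scale, the saturated vertices have expected weight at most
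\[
4\E\Big[\sum_ey_e\Big]=O(n_\zeta\kappa\log n/\rho).
\]

An edge that passes at scale $\zeta$ has its locations within distance $\Gamma\zeta$, for some $\Gamma=O(\log^2n)$. Let $d_v$ be the sum of $\Gamma\zeta_{\min}$, the length of the link of $v$ if it has one, and $2\Gamma\zeta$ over all scales $\zeta$ at which $v$ became saturated. If an edge $uv$ passes at every scale, the first two terms suffice. Otherwise let $\zeta$ be the largest scale at which it does not pass. One of its endpoints is saturated at that scale. Its locations are within distance $2\Gamma\zeta$, because it passes at scale $2\zeta$, or because $\zeta=1$ and all distances are at most $2$. This proves the inequality for potentials. Finally, $\zeta n_\zeta\kappa\le2P+\kappa$ at every scale, so $\E[\sum_vw_vd_v]=\tO(P+\kappa)$. Markov's inequality completes the proof.
\end{proof}

For each edge $uv$ of $\hat G[U]$, create the arc $(u,v)$ if $v\notin Q$ and the arc $(v,u)$ if $u\notin Q$. Each vertex of $Q$ is a source of $w_v$ units, so an admissible $f$ leaves the excess
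\[
b_v(f)=w_v\cdot[v\in Q]+\fin(v)-\fout(v).
\]
We have $|b_v(f)|\le w_v$, and $b_v(f)\ge0$ for $v\in Q$. A \emph{dual solution} consists of a potential $\varphi$ and numbers $p^+_v,p^-_v\ge0$ with $\varphi_u-\varphi_v\le p^+_u+p^-_v$ for every arc $(u,v)$. Its value is
\[
\val=\sum_{v\in Q}w_v\varphi_v-\sum_{v\in U}w_v(p^+_v+p^-_v).
\]
For $\theta$ uniform in $[0,1)$, the set $Y_\theta=\{v\in U:\varphi_v-p^+_v>\theta\}$ is a move. A vertex $v\in Q$ belongs to it with probability at least $\varphi_v-p^+_v$. A vertex $v\notin Q$ belongs to $N(Y_\theta)$ only if
\begin{equation}\label{eq:interval}
\varphi_v-p^+_v\le\theta<\varphi_v+p^-_v.
\end{equation}
Hence $\val\le\E[\gain(Y_\theta)]\le\Delta$ for every dual solution.

\begin{lemma}\label{lem:solve}
Suppose the numbers of Lemma \ref{lem:width} satisfy $\sum_vw_vd_v\le\Phi$, where $\Phi=\tO(\Delta)$. With $\tO(1)$ approximate transshipments we can find an admissible $f$, a flow $g$ in $\net$ that sends the excesses $b(f)$ to $t$, and a dual solution, such that $\cost(g)\le\val+\Delta/16$. Moreover, the flow from $v$ into its link lies between $0$ and $b_v(f)$.
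\end{lemma}
\begin{proof}
Give the arc $a=(u,v)$ the width $d_u+d_v$, so that $\Psi(f)\le2\Phi$ for every admissible $f$. For a potential $\varphi$, let $h_a=\varphi_u-\varphi_v$. Then
\[
\langle b(f),\varphi\rangle=\sum_{v\in Q}w_v\varphi_v-\langle f,h\rangle .
\]
Taking $p^+=p^-=d$ gives a dual solution, so the sum on the right is at most $\Delta+2\Phi$. Therefore $\langle b(f),\varphi\rangle\le\Delta+4\Phi$.

Run Lemma \ref{lem:scaling}. In step $j$, compute a flow $g^j$ for $b(f^j)$ and a potential $\varphi^j$ with $\cost(g^j)\le\langle b(f^j),\varphi^j\rangle+\Delta/32$. By the bound above, relative accuracy $1/\tO(1)$ suffices for this. Let $h^j$ be the vector of differences of $\varphi^j$. At the end, let $f$, $g$ and $\varphi$ be the averages over the steps. By \eqref{eq:feas}, adding $d_v\cdot O(\log n)/(\alpha T)$ to $p^+_v$ and $p^-_v$ gives a dual solution. By \eqref{eq:value},
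\[
\cost(g)\le\val+\Delta/32+2\alpha\Phi+O(\Phi\log n)/(\alpha T).
\]
Suitable $\alpha=1/\tO(1)$ and $T=\tO(1)$ give the claimed bound.

Finally, if the flow on the link of $v$ is outside the stated range, move it to the nearest end of the range, and balance the change on the ground edges of $v$ and $\loc(v)$. The first of these edges loses as much flow as the second can gain, so the cost does not grow.
\end{proof}

Let $\ell_0=1/\poly(n)$ be small enough that $\sum_e\size(e)\,\ell_0\le\Delta$. Put $\Lambda=\lceil\log_2(2/\ell_0)\rceil$, $\mu=\delta/(8\beta)$ and $I=\lceil16\beta\Lambda/\delta^2\rceil$. An edge of $H$ or a link is \emph{overloaded} if $|g_e|>\mu\size(e)$.

\begin{algorithm}[H]
\caption{Improve$(\Delta)$}\label{alg:improve}
\begin{algorithmic}[1]
\STATE Set every length to $\ell_0$, and choose $\tau\in\{1,\ldots,I\}$ uniformly at random.
\FOR{$i\leftarrow1,\ldots,\tau$}
\STATE Choose a fresh set of glue edges by Lemma \ref{lem:width}, with $\delta'=\delta/(4I)$. Give up if $\sum_vw_vd_v$ exceeds the bound of that lemma.
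\STATE Compute $f$, $g$ and a dual solution by Lemma \ref{lem:solve}.
\STATE If $i<\tau$, double the lengths of the overloaded edges and links.
\ENDFOR
\STATE Add a layer with the glue edges of iteration $\tau$ and with $c_e=\min(\omega,|g_e|+1)$.
\STATE For $O(\log n)$ random $\theta\in[0,1)$, form the move $Y'_\theta$ consisting of $Y_\theta$, the copies $z'$ with $\varphi_z>\theta$, and the connectors of those $e$ whose ends both have potential above $\theta$.
\STATE Make the best of these moves, or the empty move if it is better.
\end{algorithmic}
\end{algorithm}

\begin{proof}[Proof of Lemma \ref{lem:improve}]
For the analysis, run all $I$ iterations. Each has $\cost(g)\le\val+\Delta/16\le2\Delta$, so its doubling raises $P$ by at most $2\Delta/\mu$. Thus $P\le\Delta+2I\Delta/\mu$ throughout. As $\kappa\le2\Delta/\gamma$, Lemma \ref{lem:width} gives a bound $\Phi=\tO(\Delta)$, as Lemma \ref{lem:solve} requires. With probability at least $1-\delta/4$, no iteration gives up or chooses an unsafe glue edge.

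We prove (b). An edge or link is overloaded in at most $\Lambda$ iterations, because after that it is left out of $\net$. So it is overloaded in iteration $\tau$ with probability at most $\Lambda/I$. With probability at least $1-\delta/4$, no bichromatic edge is overloaded in that iteration. The link of $v$ never carries more than $w_v$. So the overloaded links of misplaced vertices carry at most $\beta\kappa\Lambda/I\le\delta^2\kappa/16$ in expectation, and at most $\delta\kappa/4$ with probability at least $1-\delta/4$. The remaining bichromatic edges and links of misplaced vertices carry at most $2\beta\kappa\mu=\delta\kappa/4$. The additive $1$ in each $c_e$ is negligible, so $w(\hat S)$ grows by at most $\delta\kappa$.

We prove (a). Let $F=\cost(g)-\sum_e|g_e|\ell_e$ be the total flow on the ground edges in iteration $\tau$. We first show that every move $Y$ in the enlarged graph has gain at most $F$. If $N(Y)\setminus Q$ contains a vertex of weight $\omega$, the gain is at most $0$. So assume it does not. Then $Y$ contains all or none of each glued class of new copies, and none of a class that has a sink.

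Send $f$ along the old edges and $g$ through the new connectors. Let each tied vertex that is not a sink pass its excess $b_v(f)$ along its tie. An old vertex $v$ receives flow from the layer only if $b_v(f)<0$, and then at most $|b_v(f)|$. So no flow enters $Q$, and every other old vertex receives at most $\max(\fin(v),\fout(v))\le w_v$. A connector of weight less than $\omega$ also receives at most its weight. What now remains at a linked vertex, or at a glued class without a sink, is the flow on its ground edges. Nothing remains at other vertices of $Y$. The supply $w(Y\cap Q)$ either remains in $Y$ or enters $N(Y)\setminus Q$. Hence $w(Y\cap Q)\le F+w(N(Y)\setminus Q)$, which is the claim.

Now consider $Y'_\theta$. It contains no sink. A new copy with a neighbor in $Y'_\theta$ has potential above $\theta$, so it is in $Y'_\theta$ itself. The connector of $e$ lies in $N(Y'_\theta)$ only if $\theta$ is between the potentials of the ends of $e$, which has probability at most $\ell_e$. An old vertex $v$ with a new neighbor in $Y'_\theta$ has $\varphi_v>\theta$. So \eqref{eq:interval} remains necessary for an old vertex to lie in $N(Y'_\theta)\setminus Q$. Therefore
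\[
\E[\gain(Y'_\theta)]\ge\val-\sum_ec_e\ell_e\ge F-\Delta/16-\sum_e\ell_e\ge F-\Delta/8 .
\]
The gain never exceeds $F$, so it is at least $F-\Delta/4$ with probability at least $1/2$. W.h.p.\ this holds for one of the sampled thresholds.
\end{proof}

\subsection{Computing the Guide}\label{sec:guide}

We build $H$ by merging clusters, each of which attaches itself to a sampled neighbor. The danger is a sampled vertex of $S$ that attracts many clusters from both sides. We therefore sort the clusters that choose a vertex into a few classes, each of which lies almost entirely on one side.

We state this as an abstract problem. There are $\poly(n)$ \emph{users} and \emph{tokens}. Each user holds exactly $k+1$ tokens and has a \emph{mass} in $(0,1]$. The following data are fixed but hidden from the algorithm. At most $k$ tokens are \emph{wild}. Some users, of total mass at most $\beta_0$, are \emph{bad}, and the others are \emph{good}. Each good user has a side, and good users that share a non-wild token have the same side.

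\begin{lemma}\label{lem:label}
Given $k\ge1$, $\beta_0\ge1$ and $\delta=1/\tO(1)$, each user can pick one of its tokens and one of $O(k^3\log n)$ labels, so that the following holds with probability at least $1-\delta$. Let a \emph{class} be a set of all users with the same pick. The classes can be assigned sides so that the good users on the wrong side all picked wild tokens, and have total mass at most $\beta_0\poly(k\log n)/\delta$.
\end{lemma}
\begin{proof}
Let $q_0=1/(4k)$, $M=\Theta(k^2\log n)$ and $c=100M/q_0$. We work in $O(M\log n)$ stages, each of which \emph{peels} some tokens. When a user first sees one of its tokens peeled, it picks such a token and leaves. So the remaining users hold only remaining tokens.

In each stage, sample every remaining user with probability $\rho$ times its mass, where $1/\rho$ is $2\beta_0/\delta$ times the number of stages. With probability at least $1-\delta/2$, no bad user is ever sampled, and we assume this. Let $\mathcal G$ be the graph on the remaining tokens in which two tokens are adjacent if a sampled user holds both. A token is \emph{narrow} if its degree is less than $c$.

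Run $M$ independent \emph{experiments}. Each draws $q$ uniformly from $[q_0,2q_0]$ and keeps every token with probability $q$. It \emph{splits} a token $x$ if $x$ is not kept and has neighbors in two different components of the kept subgraph. We peel all narrow tokens, and all tokens that no experiment splits.

\smallskip\noindent\emph{Progress.}
Let $\psi(q)$ be the expected number of components of the kept subgraph. Let $a_x$ be the number of components adjacent to $x$ when $x$ is left out. Keeping $x$ changes the number of components by $1-a_x$, so $\psi'(q)=\sum_x\E[1-a_x]$. It follows that
\[
\sum_x\Pr[a_x\ge2]\le-\psi'(q)+\sum_x\Pr[a_x=0].
\]
The average of $-\psi'$ on $[q_0,2q_0]$ is at most $\psi(q_0)/q_0$. Counting each component through its members gives
\[
\frac{\psi(q_0)}{q_0}\le\sum_x\E\Big[\frac1{1+\operatorname{Bin}(\deg x,q_0)}\Big]\le\sum_x\min\Big(1,\frac1{q_0\deg x}\Big).
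\]
The same minimum bounds $\Pr[a_x=0]\le(1-q_0)^{\deg x}$. Suppose that at most a $1/(100M)$ fraction of the remaining tokens are narrow. Then one experiment splits at most a $1/(25M)$ fraction in expectation, so most tokens are never split. In either case a stage peels an expected $1/(100M)$ fraction or more. Thus all tokens are peeled w.h.p.

\smallskip\noindent\emph{Labels.}
All good users of a non-wild token have one side, so only wild tokens can cause errors. Let $m_0=C c^2\log n/\rho$ for a large constant $C$. We show that w.h.p.\ each wild token $x$ causes errors of mass less than $m_0$, which proves the lemma.

If $x$ is peeled and is not narrow, all users that pick it take label $0$. Suppose $x$ has sampled users on both sides. Each of the two holds a non-wild token. With probability at least $q_0^2/2$, an experiment keeps these two tokens and no wild token. Every kept component is then on one side, so $x$ is split. W.h.p.\ this happens in some experiment. Hence the sampled users of a peeled $x$ are all on one side. W.h.p., a side on which the remaining good users of $x$ have mass at least $m_0$ contains a sampled user. So we may assign the class the side of larger mass.

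If $x$ is narrow, its sampled users hold at most $c$ tokens in total. List them as $u_1,u_2,\ldots$, always choosing next a user with the largest number of tokens seen so far. Start a new \emph{group} whenever the chosen user has an unseen token. There are at most $c$ groups. We claim that each group lies on one side.

Let $\mathit{seen}_i(u)$ count the tokens of $u$ that are held by one of $u_1,\ldots,u_{i-1}$. Let $\mathit{mix}_i\le k$ count the tokens held on both sides among $u_1,\ldots,u_i$. Call $i$ a \emph{switch} if $u_{i-1}$ and $u_i$ have different sides. We show that $\mathit{seen}_i(u_i)\le\mathit{mix}_i$ at every switch, so that $u_i$ starts a new group. This is clear at the first switch. If $j$ is the switch before $i$, then $\mathit{seen}_j(u_i)\le\mathit{seen}_j(u_j)\le\mathit{mix}_j$. Each token of $u_i$ that first appears among $u_j,\ldots,u_{i-1}$ is counted in $\mathit{mix}_i$ but not in $\mathit{mix}_j$. The claim follows.

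A user that picks $x$ takes as its label the number of a group whose members together hold all of its tokens. If there is no such group, it takes label $0$. A good user with a nonzero label shares a non-wild token with its group, so it is on the side of the group. It remains to bound the mass with label $0$. There are at most $n^{O(c)}2^{c^2}$ families of at most $c$ subsets of a set of $c$ tokens. Fix one for which the remaining users of $x$ that fit in none of its subsets have mass at least $m_0$. The probability that none of those users is sampled is at most $e^{-\rho m_0}$. The family given by the groups fits every sampled user of $x$. So by a union bound, the mass with label $0$ is less than $m_0$ w.h.p.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:guide}]
Let $K=\Theta(\epsilon^{-2}\log n)$ and $k=\lfloor(1+\epsilon/2)K\rfloor$. Initially $H$ has one node $v^\circ$ for each $v\notin N[r]$, and one node $r^\circ$ that serves as $v^\circ$ for all $v\in N[r]$. We color $r^\circ$ with $R$. This misplaces no vertex of $N[r]$.

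There are $O(\log n)$ phases. In each, every vertex $v\ne r$ creates a Poisson number of fresh tokens, with mean $Kw_v/\kappa$. The tokens on $S$ are wild. W.h.p.\ there are at most $k$ of them, and every vertex has $O(K)$ tokens. Each user obtains $k+1$ tokens, each \emph{through} some vertex $u$ adjacent to the owner $v$ of the token. We apply Lemma \ref{lem:label} with $\delta=\gamma/(C\log n)$ for a large constant $C$. For each class we add a node to $H$. We join it to $v^\circ$ for the owner $v$ of its token, and to $u^\circ$ for each vertex $u$ through which one of its users got that token. The node is colored with the side of the class. If $v\notin S$, we take this to be the side of $v$.

\smallskip\noindent\emph{The first phase.}
The users are the vertices $u\notin N[r]$. If $w(N(u))<(1+\epsilon)\kappa$ for one of them, we return the small shore $\{u\}$. Otherwise, w.h.p.\ each $u$ finds $k+1$ tokens on its neighbors and takes them through itself. Its mass is $1$ if it owns a token, and $w_u/(2\kappa)$ otherwise. The bad users are those in $S$, and their mass is at most $k+1$. A good user is on the same side as the owner of each non-wild token it holds, so Lemma \ref{lem:label} applies.

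Color $u^\circ$ like the class of $u$, and for now put $\loc(u)=u^\circ$. The misplaced vertices have mass at most some $\beta_1=\tO(1)$. Let $S^+$ consist of them and $S$. Then $w(S^+)\le(2\beta_1+1)\kappa$, and at most $k+\beta_1$ vertices of $S^+$ own a token in this phase. A bichromatic edge must join a class to $v^\circ$ for one of these owners. So there are $\tO(1)$ such edges, and they lie in at most $k+\beta_1$ components.

\smallskip\noindent\emph{Later phases.}
The users are the \emph{clusters}, that is, the components of $H$ that do not contain $r^\circ$. Each has mass $1$. We identify a cluster with the set $C$ of vertices $v$ for which it contains $v^\circ$. Note that $r\notin N[C]$. Every cluster contains a vertex that owned a token in the first phase. Choose one as its \emph{leader}.

For each $C$ separately, consider the arcs from $C$ to $N(C)$, and raise the weight of the leader to $2\kappa$. Apply Lemma \ref{lem:scaling} with $h=d=1$, $\alpha=\Theta(\epsilon)$ and $T=\Theta(\epsilon^{-2}\log n)$. Let $f^C$ be the average of the vectors $f^j$, and let $|f^C|$ be its total. By \eqref{eq:feas} and \eqref{eq:value}, a slight rescaling gives $p^+_u+p^-_v\ge1$ on all arcs, with total cost at most $(1+\epsilon/2)|f^C|+\tO(1)$. For $\theta$ uniform in $(0,1)$, the set $\{u\in C:p^+_u\ge\theta\}\cup\{v\in N(C):p^-_v\ge1-\theta\}$ covers all arcs, and its expected weight is at most that cost. Take the best of $O(\epsilon^{-1}\log n)$ thresholds. If $|f^C|<(1+\epsilon)\kappa$, then w.h.p.\ this cover has weight at most $(1+4\epsilon)\kappa$. It then misses the leader, so $C$ minus the cover is a small shore, and we return it.

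Otherwise, each token at $v\in N(C)$ is offered to $C$ through $u$ with probability $f^C_{uv}/w_v$, and through at most one $u$. The number of offers to $C$ is Poisson with mean at least $(1+\epsilon)K$. So w.h.p.\ $C$ can take $k+1$ of them. A cluster is bad if it contains a bichromatic edge or has an offer through a vertex of $S^+$. The side of a good cluster is its color. Its offers come through vertices on that side, so the owners of its non-wild tokens are on that side too. Thus Lemma \ref{lem:label} applies once we bound the number of bad clusters.

Let $\nu_i$ be the number of tokens on $S^+$ in phase $i$, plus the number of clusters with an offer through $S^+$. A vertex $u$ other than a leader carries at most $Kw_u/\kappa$ offers in expectation, so
\[
\E[\nu_i]\le2Kw(S^+)/\kappa+k+\beta_1=\tO(1).
\]
A new bichromatic edge either belongs to a bad user, or is incident to a class whose token is on $S^+$. So a cluster that has a bichromatic edge after the phase contains a bad cluster of this phase, or an owner in $S^+$ of a token of this phase. By induction, no phase has more than $k+\beta_1+\sum_i\nu_i$ bad clusters. By Markov's inequality this is at most some $\beta_2=\tO(1)$, with probability at least $1-\gamma/4$. The value $\beta_2$ does not depend on the parameter $\beta_0$ of the later phases, so we can use $\beta_0=\beta_2$ in all of them.

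A phase then adds $\tO(1)$ bichromatic edges: at most one for each bad user, one for each good user on the wrong side, and one for each class of a token on $S^+$. Every cluster is joined to another component, so the number of clusters at least halves. After $O(\log n)$ phases $H$ is connected, and each phase adds at most $2n$ edges.

Finally, for each heavy $v\notin N[r]$ we attach a new node to $v^\circ$, make it the location of $v$, and color it with the side of $v$. Heavy vertices have mass $1$, so this adds at most $\beta_1$ bichromatic edges. Afterwards no heavy vertex is misplaced.
\end{proof}

\subsection{Distributed Implementation}\label{sec:impl}

We rely on two results about a network with $n'$ nodes and diameter $D'$. First, the components of any subgraph, spanning trees of them, sums and minima over them, and sums along the root paths of a forest can be computed in $\tO(D'+\sqrt{n'})$ rounds \cite{KP95,Thurimella97}. The second result is the following.

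\begin{lemma}[Rozho\v{n}, Grunau, Haeupler, Zuzic and Li \cite{RGHZL22}]\label{lem:rghzl}
Given polynomially bounded nonnegative edge lengths, each of the following can be computed in $\tO(\xi^{-2}(D'+\sqrt{n'}))$ rounds:
\begin{enumerate}[(a)]
\item for a set of sources, a forest that connects every node to a source by a path at most $1+\xi$ times longer than its distance to the set;
\item for a demand $b$, a flow $g$ that routes it and a $1$-Lipschitz function $\varphi$ with $\cost(g)\le(1+\xi)\langle b,\varphi\rangle$.
\end{enumerate}
On a PRAM, both take near-linear work times $\xi^{-2}$, and $\poly(\log n'/\xi)$ depth.
\end{lemma}

\noindent\emph{Hosts.}
The nodes $v^\circ$ and $\loc(v)$, and the class nodes of the tokens of $v$, are simulated by $v$. A vertex of a layer is simulated where its location is, and a connector of an edge at $r^\circ$ is simulated at the other end of that edge. The locations of two adjacent vertices of $\hat G$ are equal, adjacent in $H$, or the locations of two adjacent vertices of $G$. This is preserved when a layer is added. There are $O(\log n)$ layers, so each edge of $G$ carries $\tO(1)$ edges of $H$, $\hat G$ and $\net$.

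The node $r^\circ$ and its copies have no single host. We spread each of them over a spanning tree of $G$, or of $G[V_s]$ in the instance $G_s$. We treat $r_s$ in the same way. In $\net$, the edges of this tree have length zero. An edge at a spread vertex is stored at its other endpoint, which is on the tree or next to it. Spread vertices own no tokens. They only compute sums over their edges and do binary searches, which are aggregations over the tree.

Each edge of $G$ belongs to at most one $G_s$, so a vertex adjacent to several sets $V_s$ can act separately in each instance. Such a vertex lies in $N[r_s]$. It has no link and no node of its own in $H$, and it passes its excess to the tree of $V_s$ over one edge. There is at most one class node per user and phase. Hence the networks $\net$ of all parallel instances have $\tO(\sum_s|V_s|)=\tO(n)$ nodes in total.

We add a copy of a BFS tree of $G$, with edges of length zero, to play the role of the ground $t$. Identifications are edges of length zero. The result is a network with $\tO(n)$ nodes and diameter $O(D)$, and one of its rounds takes $\tO(1)$ rounds in $G$. So each use of the tools above takes $\tO(D+\sqrt n)$ rounds for all instances together.

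\smallskip\noindent\emph{Transshipment.}
Lemma \ref{lem:rghzl}(b) bounds the sum of the duality gaps of the parallel instances, while Lemma \ref{lem:solve} needs a bound for each one. All instances use the same $\Delta$ and $\Phi$. The bound $\Delta+4\Phi$ on their optima does not refer to a target, and w.h.p.\ it holds in every instance that has not given up. With $\xi=\Delta/(64(\Delta+4\Phi))$, at least half of the instances have a gap of at most $\Delta/32$. Each instance evaluates its own gap, and we repeat on the others $O(\log n)$ times.

\smallskip\noindent\emph{The distance test.}
We use a standard ball-growing argument (compare \cite{TZ05}). Let the network have $n'$ nodes. For each rate $2^{-i}\ge1/(2n')$, do the following $O(\log n)$ times. Sample sources at that rate, and apply Lemma \ref{lem:rghzl}(a) with $\xi=1/(20\log_2n')$. An edge passes if, in some run, its two locations are in the same tree and both have depth at most $20x\log_2n'$. Such locations are at distance $O(x\log n)$.

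Conversely, let $z_1$ and $z_2$ be at distance at most $x$. Let $B_j$ be the ball of radius $10jx$ around $z_1$. Some $j\le\log_2n'$ has $|B_{j+1}|\le2|B_j|$. At a suitable rate, with constant probability $B_{j+1}$ contains exactly one source, and that source lies in $B_j$. It is within distance $(10j+1)x$ of both nodes, while every other source is farther than $(10j+9)x$ from both. So both nodes join its tree, and the edge passes.

\smallskip\noindent\emph{The remaining steps.}
The updates in Lemmas \ref{lem:scaling} and \ref{lem:width} need only messages between neighbors. In a later phase of Lemma \ref{lem:guide}, each edge is an arc for at most two clusters, and a cluster evaluates covers and selects offers by aggregation. In Lemma \ref{lem:label}, a user sends its list of $k+1$ tokens to their owners, over the edges on which they were offered. The owner of a token then knows its neighbors in $\mathcal G$, and computes groups and labels locally. An experiment is one computation of components, in the graph formed by the sampled users and their kept tokens. Gains and the weights of recorded cuts are sums.

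We store each $f_a$ through its logarithm, and round all numbers to $O(\log n)$ bits. The resulting errors are $n^{-C}$ for any desired constant $C$, and the slack in the inequalities absorbs them. Every subroutine is stopped after its allotted time, so an unsuccessful trial does no harm.

\subsection{Running Time}

The parameters are fixed in the order
\[
k,\quad\beta_1,\quad\beta_2,\quad\beta,\quad I,\quad\Phi/\Delta,\quad T,
\]
and each is polynomial in $\log n/\epsilon$ and the earlier ones. The order matters at one point. The number $I$ of reweighting iterations depends on the guide, but not on $\Phi$. This is why the glue edges can be sampled rarely enough to be safe in all iterations.

Algorithm \ref{alg:main} has $O(\epsilon^{-3}\log^3n)$ trials, each with $J+1$ consecutive calls to Separate. A call builds one guide, in $O(\log n)$ phases with $\tO(1)$ aggregations each, and calls Improve $O(\log n)$ times. Improve runs at most $I$ iterations, each with $O(\log^2n)$ distance tests and $T$ transshipments. In all, we use $\tO(1)$ operations of $\tO(D+\sqrt n)$ rounds each. The total is
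\[
\poly(\log n/\epsilon)\cdot(D+\sqrt n).
\]

On a PRAM, the graphs handled at any one time have total size $\tO(|E|)$. Components, aggregation, sorting and Lemma \ref{lem:rghzl} take $\tO(|E|)$ work and $\tO(1)$ depth. The ordering at a narrow token takes at most $c$ parallel steps, because all users without an unseen token can be listed at once. After rescaling $\epsilon$, this completes the proof of Theorem \ref{thm:main}.

\begin{remark}
The graph $\hat G$ is not a sparsifier of $G$, and the added layers may increase some cuts enormously. Each fixed target is nearly preserved with good probability, and no cut becomes lighter. Nothing more is used.
\end{remark}

The exponents of $\log n$ and $1/\epsilon$ in our bound are large, and we have not tried to reduce them. For edge cuts, the approximation scheme was followed by an exact algorithm with the same complexity. Whether this is possible for vertex cuts of arbitrary size remains open.

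\end{document}
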